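\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\gp}[1]{\langle #1\rangle}

\title{Free Decompositions of Virtually Torsion Free Pro-$p$ Groups
and Stallings' Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the finest free decomposition of a second countable virtually
torsion free pro-$p$ group, and decide when the factors containing torsion
are finite. The virtually free case contains a theorem of MacQuarrie and
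Zalesskii. The proof rests on a result valid for every pro-$p$ group $G$:
any set of derivations $G\to\F_p[[G]]$ is realized by an action on a
pro-$p$ tree with finite edge stabilizers. To obtain the tree we show that
the augmentation module of the associated affine $G$-space has a splitting
property, and use it to lift cocycles to a free pro-$p$ group with a
$G$-invariant basis. We also deduce the pro-$p$ version of Stallings'
theorem on groups with more than one end.
\end{abstract}

\section{Introduction}

This paper describes the free decompositions of pro-$p$ groups that need
not be virtually free. MacQuarrie and Zalesskii \cite{MZ}, extending the
finitely generated case \cite{HZ08}, proved that a second countable
virtually free pro-$p$ group in which non-trivial torsion elements have
finite centralizers is a free pro-$p$ product of finite groups and a free
pro-$p$ group. Zalesskii \cite{Z} showed that without countability such a
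group still embeds in a product of this kind, and that every virtually free
pro-$p$ group acts on a pro-$p$ tree with finite vertex stabilizers. Virtual
free products are known to split when they are finitely generated
\cite{WZ}, and when they are second countable, torsion free and virtually a
free product of indecomposable groups \cite{JGT}.

Call a closed subgroup $S$ of a pro-$p$ group $G$ \emph{rigid} if the
restriction map
\[H^1(G,\F_p[[G]])\longrightarrow H^1(S,\F_p[[G]])\]
is zero. Finite subgroups are rigid, as are all subgroups with
$H^1(S,\F_p[[S]])=0$. On the other hand, if $H=F\amalg\coprod_xH_x$ is open
in $G$ with $F$ free, and $S$ is rigid, then $S\cap H$ is trivial or
conjugate into some $H_x$ (Lemma \ref{rigid}). In particular, the rigid
subgroups of a virtually free group are its finite subgroups.

When $G$ is virtually torsion free, its elements of order $p$ are the
vertices of a profinite graph $\cO(G)$, in which $g$ and $h$ are joined if
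$\gp{g,h}$ is rigid. The group $G$ acts on $\cO(G)$ by conjugation. Here is
the main theorem.

\begin{theorem}\label{main}
Let $G$ be a second countable virtually torsion free pro-$p$ group.
\begin{enumerate}
\item[(i)] We have $G=F\amalg\coprod_{x\in X}G_x$, where $F$ is free
pro-$p$, $X$ is a profinite space, and each $G_x$ is either a torsion free
rigid subgroup or the stabilizer of a connected component of $\cO(G)$. Each
$G_x$ fixes a vertex in every action of $G$ on a pro-$p$ tree with trivial
edge stabilizers.
\item[(ii)] $G$ is a free pro-$p$ product of finite groups, torsion free
rigid subgroups and a free pro-$p$ group if and only if every non-trivial
torsion element has finite centralizer and lies in no infinite rigid
subgroup.
\end{enumerate}
\end{theorem}

For virtually free $G$, the ``if'' part of (ii) is the theorem of
\cite{MZ}. The principal ingredient of the proof needs no hypothesis on
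$G$. It is a pro-$p$ counterpart of the theorem of Dicks and Dunwoody on
derivations into projective modules \cite[Chapter IV]{DD}.

\begin{theorem}\label{tree}
Let $G$ be a pro-$p$ group and $\cD$ a set of continuous derivations
$G\to\F_p[[G]]$. Then $G$ acts on a pro-$p$ tree with finite edge
stabilizers in such a way that a closed subgroup $S$ fixes a vertex if and
only if every $d\in\cD$ is inner on $S$. If $G$ is second countable, the
tree can be chosen second countable.
\end{theorem}

Taking all derivations, we see that every pro-$p$ group acts on a pro-$p$
tree with finite edge stabilizers and rigid vertex stabilizers. This
contains \cite[Theorem 1.1]{Z} and extends it to arbitrary virtual free
products. The construction also gives Stallings' theorem for pro-$p$
groups.

\begin{theorem}\label{ends}
For a pro-$p$ group $G$ the following are equivalent.
\begin{enumerate}
\item[(a)] $H^1(G,\F_p[[G]])\neq0$.
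\item[(b)] $G$ acts on a pro-$p$ tree without fixing a vertex, and some
open subgroup acts freely on the edges.
\item[(c)] Some open subgroup of $G$ has the form $L\amalg\Z_p$, with $L$
possibly trivial.
\end{enumerate}
If $G$ is torsion free, they hold if and only if $G$ is $\Z_p$ or a free
pro-$p$ product of two non-trivial groups. If $G$ is finitely generated,
they hold if and only if $G$ splits non-trivially as an amalgamated free
pro-$p$ product or a pro-$p$ HNN-extension over a finite subgroup.
\end{theorem}

Ends of pro-$p$ groups were studied by Korenev \cite{K}. Weigel \cite{We}
obtained partial information on finitely generated groups with infinitely
many ends, and Wingberg's preprint \cite{Wg} gives an analogue of
Stallings' theorem for a restricted class of groups. The general problem is
recorded as open in \cite{WZ} and \cite{Z}. That a finitely generated group
satisfying (b) satisfies (a) and splits over a finite subgroup is due to
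Chatzidakis and Zalesskii \cite{CZ}, and we quote their splitting theorem
for the last sentence of Theorem \ref{ends}.

Unlike \cite{MZ} and \cite{Z}, we make no use of Weiss' theorem in proving
Theorems \ref{main} and \ref{tree}. As in \cite{DD}, a derivation is viewed
as an affine action of $G$ on $\F_p[[G]]$. We study this action through the
completed group algebra of the \emph{additive} group of $\F_p[[G]]$. The
use of profinite $G$-spaces and lifting problems to detect free products
comes from the theory of relatively projective groups \cite{HaZ,Wi}, and
the passage from an open subgroup to $G$ by coinduction is an idea of
Serre.

Second countability cannot be removed from Theorem \ref{main}(ii), by
\cite[Section 4]{HZ99}. In Section \ref{examples} we show that virtual
torsion freeness cannot be removed either, and that the last sentence of
Theorem \ref{ends} needs finite generation. Throughout, subgroups are
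closed, maps are continuous, and $G$-spaces are profinite.

\section{Modules}

Let $G$ be a pro-$p$ group, $k=\F_p$ and $\Lambda=k[[G]]$. For a non-empty
$G$-space $T$, let $\Delta(T)$ be the kernel of the augmentation
$\varepsilon:k[[T]]\to k$. For a derivation $d:G\to\Lambda$, let $T_d$ be
the space $\Lambda$ with the action
\[g\cdot t=gt+d(g).\]
Then $d$ is inner on $S$ if and only if $S$ fixes a point of $T_d$. Our aim
in this section is to establish a cohomological property of $T_d$,
Proposition \ref{affine}.

We use the following standard facts \cite{RZ}. The orbit map of a free
action of a profinite group on a profinite space has a section. An inverse
limit of projective profinite $\Lambda$-modules is projective, and a
projective module is a product of copies of $\Lambda$. For $K\leq G$, the
fixed points $\Lambda^K$ are $0$ if $K$ is infinite and
$(\sum_{g\in K}g)\Lambda$ if $K$ is finite.

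For graphs we refer to \cite{R,RZ2}. A profinite graph $\Gamma$ with vertex
space $V$ is a \emph{pro-$p$ tree} if the boundary map
$k[[\Gamma/V,*]]\to\Delta(V)$ is an isomorphism. The edge set
$\Gamma\setminus V$ need not be closed. The fixed set of a pro-$p$ group
acting on a pro-$p$ tree is empty or a subtree, and is non-empty if the
group is finite \cite[Theorems 3.7 and 3.9]{RZ2}. Thus an element fixing no
edge fixes at most one vertex. The Cayley graph of the free pro-$p$ group
on a pointed profinite space is a pro-$p$ tree. A free product
$F\amalg\coprod G_x$ with $F$ free acts on its standard pro-$p$ tree with
trivial edge stabilizers, and the non-trivial vertex stabilizers are the
conjugates of the non-trivial $G_x$.

\begin{lemma}\label{fixed}
Let $K$ be a pro-$p$ group, $Z$ a $K$-space and $f:Z\to k$ an invariant
function vanishing on $Z^K$. Then the linear extension of $f$ vanishes on
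$k[[Z]]^K$.
\end{lemma}

\begin{proof}
The support $Z'$ of $f$ is clopen, invariant and without fixed points. So
it has a finite quotient $K$-set $Z_0$ without fixed points through which
$f|_{Z'}$ factors, and $f$ factors through $k[[Z]]\to k[[Z']]\to k[Z_0]$. A
fixed element of $k[Z_0]$ is a combination of orbit sums, and every orbit
has size divisible by $p$.
\end{proof}

If $H$ is open in $G$ and $Z$ is an $H$-space, then $\Map_H(G,Z)$ is the
space of maps $\varphi$ with $\varphi(hx)=h\varphi(x)$ for $h\in H$. It is
a $G$-space via $(g\varphi)(x)=\varphi(xg)$.

\begin{lemma}\label{rigid}
Suppose that an open subgroup $H$ of $G$ acts with trivial edge stabilizers
on a pro-$p$ tree with vertex space $V$. Then $\Delta(V)$ is a projective
$k[[H]]$-module, and $S\cap H$ fixes a vertex for every rigid $S\leq G$.
\end{lemma}

\begin{proof}
The module $\Delta(V)$ is the inverse limit of the free modules $k[[E]]$,
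where $E$ runs over the invariant compact open sets of edges. So it is
projective, and $\Map_H(G,\Delta(V))$ is a product of copies of $\Lambda$.
Put $Z=\varepsilon^{-1}(1)\subseteq k[[V]]$. Then $\Map_H(G,Z)$ is an
affine space over this product, so it is a product of $G$-spaces of the
form $T_d$. Hence $S$ fixes one of its points $\varphi$, and $S\cap H$
fixes $\varphi(1)\in Z$. Lemma \ref{fixed}, applied to the constant
function $1$, shows that $V^{S\cap H}\neq\emptyset$.
\end{proof}

\begin{lemma}\label{tau}
If an open normal subgroup $U$ acts freely on the $G$-space $Z$, then for
every derivation $d:G\to\Lambda$ there is a $G$-map $Z\to T_d$.
\end{lemma}

\begin{proof}
Let $q:\Lambda\to k[[U]]$ be the projection killing the other cosets of
$U$, and let $T'$ be $k[[U]]$ with the $U$-action defined by the derivation
$qd|_U$. The $G$-map
\[T_d\to\Map_U(G,T'),\qquad t\mapsto(g\mapsto q(g\cdot t))\]
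is bijective, since giving $q(g\cdot t)$ amounts to giving the component of
$t$ in $k[[g^{-1}U]]$. As $Z\cong U\times Z/U$, there is a $U$-map
$f:Z\to T'$. Send $z$ to $(g\mapsto f(gz))$.
\end{proof}

For a $G$-space $T$ and an open normal subgroup $U$ put
\[R_U=\{(t,t')\in T^2\mid t=t'\ \text{or}\ U_t\cap U_{t'}\neq1\}.\]
Call a function $\delta:T^3\to k$ \emph{closed} if
\begin{equation}\label{closed}
\delta(t_1,t_2,t_3)-\delta(t_0,t_2,t_3)+\delta(t_0,t_1,t_3)
-\delta(t_0,t_1,t_2)=0 .
\end{equation}

\begin{definition}
A non-empty $G$-space $T$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] every $R_U$ is closed in $T^2$;
\item[(A2)] for every invariant closed $\delta:T^3\to k$ there is an
invariant $\beta:T^2\to k$ with
\begin{equation}\label{cobound}
\delta(t_0,t_1,t_2)=\beta(t_0,t_1)+\beta(t_1,t_2)-\beta(t_0,t_2),
\end{equation}
such that $\beta$ vanishes on $(T^K)^2$ for every $K\leq G$ for which
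$\delta$ vanishes on $(T^K)^3$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{split}
If the map $\partial:k[[T^2]]\to\Delta(T)$, $(t,t')\mapsto t'-t$, has a
$\Lambda$-linear section $\sigma$, then $T$ satisfies {\rm(A2)}. In
particular, the vertex space of a pro-$p$ tree on which $G$ acts with
trivial edge stabilizers is admissible.
\end{lemma}

\begin{proof}
Extend $\delta$ linearly to $k[[T^3]]=k[[T]]\widehat\otimes k[[T^2]]$. For
$z\in\ker\partial$, equation \eqref{closed} shows that $\delta(t\otimes z)$
is independent of $t\in T$. Therefore
\[\beta(e)=\delta\bigl(t\otimes(e-\sigma\partial e)\bigr)\qquad(e\in T^2)\]
is independent of $t$, and hence invariant. On the right of
\eqref{cobound} the terms involving $\sigma$ cancel. What remains is
$\delta(t,t_0,t_1)+\delta(t,t_1,t_2)-\delta(t,t_0,t_2)$, which equals
$\delta(t_0,t_1,t_2)$ by \eqref{closed}.

Suppose that $\delta$ vanishes on $(T^K)^3$ and $e\in(T^K)^2$. Choose
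$t\in T^K$. Then $K$ fixes $t\otimes(e-\sigma\partial e)$, so $\beta(e)=0$
by Lemma \ref{fixed}.

For the vertex space of a tree with trivial edge stabilizers, $R_U$ is the
diagonal and $\sigma$ exists by Lemma \ref{rigid}.
\end{proof}

\begin{proposition}\label{affine}
For every derivation $d:G\to\Lambda$ the space $T=T_d$ is admissible.
Moreover, if $(t,t')\in R_U$ then $t$ and $t'$ have the same image in
$k[G/U]$.
\end{proposition}

\begin{proof}
If $K$ fixes $t$, then $T^K=t+\Lambda^K$. Hence $R_U$ consists of the pairs
\[\bigl(t,\ t+(1+g+\dots+g^{p-1})\lambda\bigr),\qquad
g\in U,\quad g^p=1,\quad g\cdot t=t,\quad\lambda\in\Lambda,\]
the diagonal arising from $g=1$. This gives the last assertion and, by
compactness, (A1).

\medskip
\noindent\emph{Case 1: $G$ is second countable.} We construct the section
required by Lemma \ref{split}. Regard $k[[T]]$ as the completed group
algebra of the additive pro-$p$ group $\Lambda$, with group elements
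written $[\lambda]$. Then $\Delta(T)$ is its augmentation ideal $J$. There
are two actions of $G$ on this algebra: the \emph{linear} action by ring
automorphisms, $g([\lambda])=[g\lambda]$, and the given \emph{affine}
action $g\cdot a=[d(g)]\,g(a)$.

For $U$ open and normal, the group algebra of the additive group $k[G/U]$
is
\[k[u_q\mid q\in G/U]/(u_q^p\mid q\in G/U),\qquad u_q=[q]-1.\]
Let $X_U$ be the set of non-zero functions $x:G/U\to\{0,\dots,p-1\}$,
together with a base point $*$. Put $u^x=\prod_qu_q^{x(q)}$ and $u^*=0$.
The $u^x$ with $x\neq*$ form a basis of the augmentation ideal. For
$U'\leq U$ the projection sends monomials to monomials or to zero. The
resulting map $X_{U'}\to X_U$ sums a function over fibres, and takes the
value $*$ if one of the sums is at least $p$. With $X=\varprojlim X_U$ we
obtain an isomorphism
\[k[[X,*]]\to J,\qquad x\mapsto u^x,\]
equivariant for the linear action. A point $x\neq*$ of $X$ is a non-empty
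finite multiset in $G$; write $|x|$ for its size. The closed span $J_n$ of
the $u^x$ with $|x|\geq n$ is the closure of $J^n$, and $\bigcap_nJ_n=0$.

Let $X(U)\subseteq X$ be the preimage of $X_U\setminus\{*\}$, a clopen
$G$-invariant set. A multiset in $X(U)$ has fewer than $p$ elements in each
coset of $U$. Every orbit on $G$ of a non-trivial subgroup of $U$ lies in
one such coset and has at least $p$ elements. So $U$ acts freely on $X(U)$.
Choose open normal subgroups $U_1\geq U_2\geq\cdots$ with trivial
intersection. Applying Lemma \ref{tau} to $X(U_1)$ and to each
$X(U_{i+1})\setminus X(U_i)$ gives a $G$-map $\tau:X\setminus\{*\}\to T$.

Define linear maps $\theta:J\to J$ and $\theta':J\to k[[T^2]]$ by
\[\theta(u^x)=[\tau(x)]u^x,\qquad
\theta'(u^x)=[\tau(x)]\otimes[\tau(x)]u^x.\]
They are well defined and continuous, because the right hand sides tend to
$0$ as $x\to*$ (the open ideals form a base of neighbourhoods of $0$). Both
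carry the linear action to the affine action, and $\partial\theta'=\theta$.
Since $(\theta-1)J_n\subseteq J_{n+1}$, the map $\theta$ is bijective. Thus
$\theta'\theta^{-1}$ is a $\Lambda$-linear section of $\partial$.

\medskip
\noindent\emph{Case 2: $G$ is arbitrary.} Let $\delta$ be as in (A2). It
factors through $k[G/U_0]^3$ for some open normal $U_0$. Choose open normal
subgroups $U_{i+1}\leq U_i$ such that $d(U_{i+1})$ maps to $0$ in
$k[G/U_i]$, and put $N=\bigcap U_i$. Then $G'=G/N$ is second countable and
$d$ induces a derivation $d':G'\to k[[G']]$. The function $\delta$ comes
from an invariant closed function $\delta'$ on the quotient $T'=T_{d'}$ of
$T$. Take $\beta'$ from Case 1 and let $\beta$ be its pullback.

Suppose that $\delta$ vanishes on $(T^K)^3\neq\emptyset$. If $K$ is finite
and $K\cap N=1$, then $\Lambda^K$ maps onto $k[[G']]^K$, so $T^K$ maps onto
$(T')^K$. Then $\delta'$ vanishes on $((T')^K)^3$, and so $\beta'$ vanishes
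on $((T')^K)^2$. In all other cases $\Lambda^K$ maps to $0$, so $T^K$ maps
to a single point $t'$, and $\beta'(t',t')=\delta'(t',t',t')=0$.
\end{proof}

\section{Construction of the tree}

Let $G$ act by automorphisms on a pro-$p$ group $Q$. By a \emph{cocycle}
on a $G$-space $T$ we mean a $G$-map $c:T^2\to Q$ with
$c(t,t')c(t',t'')=c(t,t'')$.

Suppose that $Q=F(Y,*)$ is free on a pointed $G$-space $Y$. Its Cayley
graph is $Q\times Y$, with vertex space $Q\times\{*\}$ and with $(f,y)$
joining $f$ to $fy$. Given a cocycle $c$ and a point $t_0\in T$, the
formula
\begin{equation}\label{action}
g\cdot(f,y)=\bigl(c(t_0,gt_0)\,g(f),\ gy\bigr)
\end{equation}
defines an action of $G$ on this pro-$p$ tree. The stabilizer of $(f,y)$
lies in $G_y$, and $t\mapsto c(t_0,t)$ is a $G$-map from $T$ to the vertex
space. Our task is therefore to produce cocycles with values in free
groups.

For an open normal subgroup $U$, let $P_U$ be the space of transversals of
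$U$ in $G$. The group $G$ acts on it by left multiplication, and $U$ acts
freely.

\begin{proposition}\label{lift}
Let $T$ be an admissible $G$-space, $U$ an open normal subgroup, $A$ a
finite $k[G/U]$-module and $c_0:T^2\to A$ a cocycle vanishing on $R_U$. Let
$F$ be the free pro-$p$ group on the $G$-space $Y=P_U\times A$, and let
$\pi:F\to A$ extend the second projection. Then there is a cocycle
$c:T^2\to F$ with $\pi c=c_0$.
\end{proposition}

\begin{proof}
Let $W\cong U\wr(G/U)$ be the pro-$p$ group of permutations of $G$ that
commute with right multiplication by $U$ and induce a left translation of
$G/U$. It contains $G$, acting by left multiplication. It acts on $P_U$,
and on $A$ through $G/U$, hence on $Y$ and $F$. The map $\pi$ is
$W$-equivariant. The action on $P_U$ is transitive, and the stabilizer
$W_0$ of a chosen transversal is finite, being isomorphic to $G/U$.

For $K\leq W$ put $F_K=\gp{Y^K}\leq F$. Let $K\leq G$. If $K\cap U\neq1$
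then $F_K=1$. If $K\cap U=1$ then $K$ acts freely on $G/U$ and so preserves
a transversal. In that case $K$ is conjugate in $W$ to a subgroup of $W_0$,
and $\pi(F_K)=A^K$.

Consider the pairs $(N,c)$, where $N\leq\ker\pi$ is normal in $F\rtimes W$
and $c:T^2\to F/N$ is a cocycle lifting $c_0$ such that
\begin{equation}\label{constraint}
c(e)\in F_{G_e}N/N\qquad\text{for all }e\in T^2.
\end{equation}
By the previous paragraph and the hypothesis on $c_0$, one such pair is
$(\ker\pi,c_0)$. By compactness, the inverse limit of a descending chain of
compatible pairs is again a pair. So there is a minimal pair $(N,c)$, and
we must show that $N=1$.

If not, choose $N'\leq N$ of index $p$ and normal in $F\rtimes W$. The
group $C=N/N'\cong k$ is centralized by $F\rtimes W$. Call $K\leq W$
\emph{tight} if $F_K\cap N\leq N'$. Conjugates and overgroups of tight
subgroups are tight. If $K$ is tight then $F_KN'/N'$ injects into $F/N$,
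and otherwise $F_KN'=F_KN$.

Let $\Sigma\subseteq T^2$ consist of the diagonal and of all $e$ with $G_e$
tight. For $e\in\Sigma$ define $b_0(e)\in F/N'$ to be $1$ if $e$ is
diagonal, and the unique lift of $c(e)$ to $F_{G_e}N'/N'$ if $G_e$ is
tight. These rules agree when both apply, and $b_0$ is $G$-equivariant.
Note that $R_U\subseteq\Sigma$ and $b_0=1$ on $R_U$.

\medskip
\noindent\emph{Claim: $b_0$ extends to a continuous $G$-map
$b:T^2\to F/N'$ lifting $c$.}

\medskip
For a tight subgroup $L\leq W_0$, the set
\[\bigl\{(e,w(f)N')\mid e\in T^2,\ w\in W,\ f\in F_L,\
wLw^{-1}\leq G_e,\ w(f)N=c(e)\bigr\}\]
is compact. It lies in the graph of $b_0$, since both $b_0(e)$ and $w(f)N'$
are lifts of $c(e)$ to $F_{wLw^{-1}}N'/N'$. If $e\in\Sigma\setminus R_U$
then $G_e\cap U=1$, so $G_e$ is conjugate to such an $L$. Thus the graph of
$b_0$ is the union of these finitely many sets and $R_U\times\{1\}$. By
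(A1) it is compact, so $\Sigma$ is closed and $b_0$ is continuous.

Let $E=\{(e,q)\in T^2\times F/N'\mid q\text{ lifts }c(e)\}$. The group $C$
acts simply transitively on each fibre of $E\to T^2$, commuting with $G$.
By \eqref{constraint}, $G_e$ fixes a point of the fibre over $e$, and hence
all its points. So $C$ acts freely on $E/G$, with quotient $T^2/G$. A
section of $E/G\to T^2/G$ gives a $G$-map $b_1:T^2\to F/N'$ lifting $c$.
The function $b_0b_1^{-1}:\Sigma/G\to C$ extends to $T^2/G$, and
multiplying $b_1$ by an extension proves the claim.

\medskip
Now put $\delta(t_0,t_1,t_2)=b(t_0,t_1)b(t_1,t_2)b(t_0,t_2)^{-1}\in C$.
This function is invariant, and it is closed by associativity. If
$K\leq G$ is tight, then $b$ maps $(T^K)^2$ into $F_KN'/N'$, which meets
$C$ trivially. So $\delta$ vanishes on $(T^K)^3$. Take $\beta:T^2\to C$
from (A2). Then $c'=b\beta^{-1}$ is a cocycle lifting $c$. If $G_e$ is
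tight then $c'(e)=b_0(e)\in F_{G_e}N'/N'$. If it is not, every lift of
$c(e)$ lies in $F_{G_e}N'/N'$. Hence $(N',c')$ satisfies
\eqref{constraint}, contradicting minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tree}]
Put $T=\prod_{d\in\cD}T_d$. Consider the pairs $\alpha=(U,\bar d)$, where
$U$ is open and normal and $\bar d:G\to k[G/U]$ is the reduction of some
$d\in\cD$. For each $\alpha$ choose such a $d$. By Propositions
\ref{affine} and \ref{lift}, the cocycle on $T_d$ sending $(t,t')$ to the
image of $t'-t$ in $k[G/U]$ lifts along
\[\pi_\alpha:F(Y_\alpha)\to k[G/U],\qquad Y_\alpha=P_U\times k[G/U].\]
Pulling back to $T$, we get a cocycle $c_\alpha:T^2\to F(Y_\alpha)$ with
\begin{equation}\label{reduction}
\pi_\alpha c_\alpha(0,g\cdot0)=\bar d(g).
\end{equation}

We combine these cocycles. Index the pairs by ordinals. Let $F_{<\lambda}$
be the free pro-$p$ group on the pointed space obtained by adding a point
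at infinity to $\bigsqcup_{\alpha<\lambda}Y_\alpha$. We construct cocycles
$c_{<\lambda}:T^2\to F_{<\lambda}$, compatible under the natural
projections, such that $c_{<\lambda}$ projects to $c_\alpha$ for each
$\alpha<\lambda$. We start with the trivial cocycle and take inverse limits
at limit ordinals.

Suppose that $c'=c_{<\lambda}$ is given. We have
$F_{<\lambda+1}=F_{<\lambda}\amalg F(Y_\lambda)$. Lemma \ref{tau}, applied
in each coordinate, gives a $G$-map $\tau:Y_\lambda\to T$. For $t\in T$
define a homomorphism
\[\varphi_t:F(Y_\lambda)\to F_{<\lambda+1},\qquad
y\mapsto c'(t,\tau y)\,y\,c'(\tau y,t).\]
The map $(t,f)\mapsto\varphi_t(f)$ is continuous and equivariant, and
$c'(t,t')\varphi_{t'}(f)=\varphi_t(f)c'(t,t')$. It follows that
\[c_{<\lambda+1}(t,t')=\varphi_t\bigl(c_\lambda(t,t')\bigr)\,c'(t,t')\]
is a cocycle. Killing $Y_\lambda$ turns it into $c'$, and killing
$F_{<\lambda}$ turns it into $c_\lambda$, as required.

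We arrive at a cocycle $c:T^2\to F(Y,*)$ projecting to every $c_\alpha$,
where $Y=\{*\}\cup\bigsqcup_\alpha Y_\alpha$. Let $G$ act on the Cayley
graph by \eqref{action}, with $t_0=0$. Edge stabilizers are finite, because
an open subgroup acts freely on each $Y_\alpha$.

If every $d\in\cD$ is inner on $S$, then $S$ fixes a point of $T$, and
hence a vertex. Conversely, by \eqref{reduction}, each $\pi_\alpha$ gives a
$G$-map from the vertex space to $k[G/U]$ with the affine action defined by
$\bar d$. So if $S$ fixes a vertex, then for each $d\in\cD$ it has a fixed
point in every quotient $k[G/U]$ of $T_d$, and by compactness in $T_d$.

Finally, if $G$ is second countable then there are countably many pairs
$\alpha$ and each $Y_\alpha$ is second countable. Hence so is the tree.
\end{proof}

\section{Proof of the main theorem}

We need the following result, which goes back to Mel'nikov.

\begin{theorem}[{\cite[Theorem 9.6.1]{R}, see also \cite[Theorem 2.6]{CZ}}]
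\label{melnikov}
Let a pro-$p$ group $G$ act with trivial edge stabilizers on a second
countable pro-$p$ tree with vertex space $V$. Then there is a section
$s:V/G\to V$ such that $G=F\amalg\coprod_{x\in V/G}G_{s(x)}$, with $F$ free
pro-$p$.
\end{theorem}

Recall that the connected components of a profinite graph $\Gamma$ form a
profinite space $\pi_0(\Gamma)$. A map from $\Gamma$ to a profinite space
factors through $\pi_0(\Gamma)$ if it is constant along edges, and
$k[[\pi_0(\Gamma)]]$ is the cokernel of the boundary map.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma$ be the second countable tree given by Theorem \ref{tree} for
the set of all derivations, and let $V$ be its vertex space. A subgroup is
rigid exactly when it fixes a vertex. The set $\Omega$ of elements of order
$p$ is closed, since $G$ is virtually torsion free. By compactness of $V$,
the set of pairs in $G^2$ generating a rigid subgroup is closed. So
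$\cO=\cO(G)$ is indeed a profinite graph.

\medskip
(i) Let $I=\{(g,m)\in\Omega\times\Gamma\mid gm=m\}$. This compact set
projects onto $\Omega$ and onto the closed invariant subgraph
$\Gamma_1=\bigcup_{g\in\Omega}\Gamma^g$. Send $g\in\Omega$ to the component
of $\Gamma_1$ containing the subtree $\Gamma^g$. Send $m\in\Gamma_1$ to the
component of $\cO$ containing $\Omega\cap G_m$, whose elements are pairwise
adjacent. Both maps are continuous, because they become so when pulled back
to $I$. Both are constant along edges. They therefore induce mutually
inverse $G$-maps between $\pi_0(\cO)$ and $\pi_0(\Gamma_1)$.

Collapse each component of $\Gamma_1$ to a vertex, obtaining a second
countable profinite graph $\Gamma'$. Its boundary map is obtained from the
isomorphism $k[[\Gamma/V,*]]\to\Delta(V)$ by factoring out the closed span
of the edges of $\Gamma_1$ and the image of this span. So $\Gamma'$ is a
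pro-$p$ tree. Its edge stabilizers are finite without elements of order
$p$, hence trivial. Its vertex stabilizers are torsion free rigid subgroups
and stabilizers of points of $\pi_0(\cO)$. Theorem \ref{melnikov} gives the
decomposition.

Now let $G$ act on any pro-$p$ tree with trivial edge stabilizers. Rigid
subgroups fix vertices by Lemma \ref{rigid}. The map sending $g\in\Omega$
to its unique fixed vertex is equivariant, has closed graph, and takes the
same value on adjacent elements. It is thus constant on each component of
$\cO$, and the stabilizer of the component fixes this value.

\medskip
(ii) Suppose that $G$ has such a decomposition, and let $g\neq1$ be
torsion. It fixes a unique vertex $v$ of the standard tree, and $G_v$ is
finite. The centralizer of $g$ fixes $v$, and by Lemma \ref{rigid} so does
every rigid subgroup containing $g$. These groups are therefore finite.

For the converse it suffices, by (i), to show that the vertex set $C$ of a
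component of $\cO$ is finite. Indeed, the stabilizer of $C$ then has a
subgroup of finite index centralizing an element of order $p$.

The finite subgroups of $G$ have bounded order, and the non-trivial ones
have finite normalizers. As in \cite{HZ08}, it follows that distinct
maximal finite subgroups intersect trivially. Otherwise choose two,
$K_1\neq K_2$, with $D=K_1\cap K_2\neq1$ as large as possible. A maximal
finite subgroup containing $N_G(D)$ meets each $K_i$ in a group containing
$N_{K_i}(D)>D$, so it equals both, which is absurd.

Write $K(h)$ for the maximal finite subgroup containing $h\in\Omega$. By
hypothesis, $x\in K(h)$ if and only if $\gp{h,x}$ is rigid. So adjacent
elements have the same $K(h)$, and the relation $x\in K(h)$ is closed in
$\Omega\times G$. Let $U$ be a torsion free open normal subgroup. By
compactness,
\begin{equation}\label{semi}
K(h')\subseteq K(h)U\qquad\text{for all $h'\in\Omega$ near $h$.}
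\end{equation}
Choose $g\in C$ with $|K(g)|$ minimal, and let $C_0$ be the set of $h\in C$
with $|K(h)|=|K(g)|$. Finite subgroups inject into $G/U$, so \eqref{semi}
shows that $C_0$ is open in $C$ and that $h\mapsto K(h)U$ is locally
constant on $C_0$. The compact set $C\setminus C_0$ is disjoint from
$K(g)$. Hence for all small $U$ the clopen subset $C\cap K(g)U$ of $C$ lies
in $C_0$. Its subset
\[\{h\in C\mid K(h)U=K(g)U\}\]
is then clopen in $C$, non-empty and closed under adjacency. By
connectedness it is all of $C$. Letting $U$ shrink, we get
$C\subseteq K(g)$.
\end{proof}

\section{Ends}

Theorem \ref{melnikov} is not available for groups that are not second
countable. The next two results replace it in the proof of Theorem
\ref{ends}. Write $\bar G=G/\Phi(G)$.

\begin{lemma}\label{idempotent}
Let $s:G\to B_1\amalg B_2$ and $r_i:B_i\to G$ be homomorphisms of pro-$p$
groups, and let $s_i$ be $s$ followed by the projection to $B_i$. Suppose
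that the $r_is_i$ induce idempotents $e_i$ on $\bar G$ with $e_1+e_2=1$.
Then $G=G_1\amalg G_2$, where $\bar G_i\cong e_i\bar G$ and $G_i$ embeds in
$B_i$.
\end{lemma}

\begin{proof}
Let $G^{(1)}=G,G^{(2)},\dots$ be the lower $p$-central series.
Endomorphisms that agree on $\bar G$ agree on every $G^{(n)}/G^{(n+1)}$. So
an endomorphism $\varphi$ that is idempotent on $\bar G$ is idempotent on
all these factors. Suppose that a power $\psi$ of $\varphi$ is idempotent
on $G/G^{(n)}$. For $g\in G/G^{(n+1)}$ write $\psi^2(g)=\psi(g)\eta$ with
$\eta\in G^{(n)}/G^{(n+1)}$. Then $\psi^{j+1}(g)=\psi^j(g)\psi(\eta)$ for
$j\geq2$, so $\psi^{2p}(g)=\psi^p(g)$. By induction, the sequence
$\varphi^{p^m}$ is eventually constant and idempotent on each $G/G^{(n)}$.
Its limit $\rho$ is an idempotent endomorphism of $G$ that agrees with
$\varphi$ on $\bar G$ and satisfies $\ker\varphi\leq\ker\rho$. In
particular, if $\varphi$ is the identity on $\bar G$, then $\rho$ is onto,
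hence the identity, and $\varphi$ is injective.

Apply this to $r_is_i$ to obtain $\rho_i$, and put $G_i=\rho_i(G)$. Then
$\bar G_i\cong e_i\bar G$ and $s_i$ is injective on $G_i$. The natural map
$j:G_1\amalg G_2\to G$ is onto, since it is onto on Frattini quotients. The
endomorphism $(\rho_1r_1\amalg\rho_2r_2)sj$ of $G_1\amalg G_2$ is the
identity on the Frattini quotient. So it is injective, and hence so is $j$.
\end{proof}

\begin{proposition}\label{product}
Let $G$ act on a pro-$p$ tree with trivial edge stabilizers and no fixed
vertex. If the vertex stabilizers do not generate $G$, then
$G\cong L\amalg\Z_p$ for some $L$. If they do, then $G$ is a free pro-$p$
product of two non-trivial groups.
\end{proposition}

\begin{proof}
Let $V$ be the vertex space. Put $\Pi=G\amalg\gp z$ with
$\gp z\cong\Z_p$, and let $\omega:\Pi\to k$ kill $G$ and send $z$ to $1$.
Suppose given a homomorphism $\chi:G\to k$ and a function $f:V\to k$ with
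$f(gv)=f(v)+\chi(g)$. By Lemma \ref{split} and Proposition \ref{lift} with
$U=G$, the cocycle $f(v')-f(v)$ lifts to $F(G\times k)$. Map this group to
$\Pi$ by $(g,j)\mapsto gz^jg^{-1}$ for $0\leq j<p$. We get a cocycle $c$
with values in the normal closure of $z$, such that
$\omega c(v,v')=f(v')-f(v)$. Fix $v_0\in V$. Then
\[s:G\to\Pi,\qquad s(g)=c(v_0,gv_0)\,g\]
is a homomorphism. It induces $a\mapsto(a,\chi(a))$ on Frattini quotients,
and
\begin{equation}\label{conj}
s(g)=c(v_0,v)\,g\,c(v_0,v)^{-1}\qquad\text{for }g\in G_v .
\end{equation}

If the vertex stabilizers do not generate $G$, take $\chi\neq0$ vanishing
on all of them. A function $f$ exists because $G/\ker\chi$ acts freely on
$V/\ker\chi$. Choose $x\in G$ with $\chi(x)=1$, and follow $s$ by the
endomorphism of $\Pi$ that fixes $G$ and sends $z$ to $x^{-1}z$. Lemma
\ref{idempotent} applies, with $r_1=\mathrm{id}_G$, $r_2(z)=x$,
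$e_1(a)=a-\chi(a)\bar x$ and $e_2(a)=\chi(a)\bar x$. The factor $G_2$ is
non-trivial and embeds in $\Z_p$, so $G_2\cong\Z_p$.

Suppose that the vertex stabilizers generate $G$. The conjugates of one
proper subgroup do not generate a pro-$p$ group, so at least two orbits of
vertices have non-trivial stabilizers. Take $\chi=0$ and an invariant
$f:V\to\{0,1\}$ separating two such orbits, with $f(v_0)=0$. Then $s$ maps
into
\[\ker\omega=\gp{z^p}\amalg\coprod_{j=0}^{p-1}z^jGz^{-j}.\]
Project onto the factors $j=0,1$ to get $s':G\to G\amalg G$, and take
$r_1=r_2=\mathrm{id}_G$. By \eqref{conj}, on the image of $G_v$ in $\bar G$
the pair $(e_1,e_2)$ is $(1,0)$ if $f(v)=0$ and $(0,1)$ if $f(v)=1$. These
images span $\bar G$, so Lemma \ref{idempotent} applies.

It remains to see that $e_1,e_2\neq0$. If $e_2=0$, then $s'_1$ is the
identity on $\bar G$, hence injective by the proof of that lemma. But by
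\eqref{conj} it kills every $G_v$ with $f(v)=1$, a contradiction. The case
$e_1=0$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ends}]
(a)$\Rightarrow$(b). Let $d$ be a derivation that is not inner. By
compactness, some reduction $\bar d:G\to k[G/U]$ is not inner. Use the
single cocycle $c_\alpha$, $\alpha=(U,\bar d)$, from the proof of Theorem
\ref{tree} to make $G$ act on the Cayley graph of $F(Y_\alpha)$. Then $U$
acts freely on the edges, and by \eqref{reduction} no vertex is fixed by
$G$.

(b)$\Rightarrow$(c). Here $G$ is infinite. Let $U$ be an open normal
subgroup acting freely on the edges. A vertex fixed by $U$ would be unique,
and so fixed by $G$. Thus Proposition \ref{product} applies to $U$. Either
(c) follows at once, or $U=U_1\amalg U_2$ with both factors non-trivial. In
the latter case take a homomorphism $U\to k$ that is non-zero on both
factors. Its kernel has a free factor that is free of rank $p-1$, by the
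Kurosh theorem for open subgroups \cite[Theorem 9.1.9]{RZ}.

(c)$\Rightarrow$(a). The group $L\amalg\Z_p$ fixes no vertex of its
standard tree, so by Lemma \ref{rigid} the group $G$ is not rigid in
itself.

Each of the splittings in the last two sentences of the theorem implies (b),
through its standard tree. Conversely, assume (b), so that the edge
stabilizers are finite. If $G$ is torsion free, apply Proposition
\ref{product}. If $G$ is finitely generated, apply \cite[Theorem 4.2]{CZ}:
a finitely generated pro-$p$ group acting on a pro-$p$ tree without a
global fixed point splits non-trivially, as an amalgamated free pro-$p$
product or an HNN-extension, over an edge stabilizer.
\end{proof}

\section{Examples}\label{examples}

\begin{example}
\emph{Theorem \ref{main}(ii) fails without virtual torsion freeness.} Let
$G_n$ be the pro-$p$ group
\[\gp{a_1,\dots,a_{2^n}\mid a_i^p=1,\ [a_i,a_{i+1}]=1\ (i<2^n)}.\]
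It is the fundamental group of a path of finite groups, with vertex groups
$\gp{a_1},\gp{a_1,a_2},\gp{a_2},\dots,\gp{a_{2^n}}$ and edge groups
$\gp{a_i}$. The map $G_{n+1}\to G_n$ sending $a_{2i-1}$ and $a_{2i}$ to
$a_i$ induces a map of standard trees, which collapses some edges. So the
second countable group $G=\varprojlim G_n$ acts on the inverse limit of
these trees, with stabilizers of order at most $p^2$. The kernel of the map
$G\to k$ given by $a_i\mapsto1$ acts freely on the edges. By Lemma
\ref{rigid}, all rigid subgroups of $G$ are finite.

A non-trivial torsion element of $G_n$ is conjugate to some
$g=a_i^ra_{i+1}^s$ with $p\nmid r$ (omit generators whose index is out of
range). Abelianizing shows that $g$ is not conjugate into $\gp{a_{i-1}}$ or
$\gp{a_{i+1}}$. So it fixes just one vertex in the splitting of $G_n$ over
these groups with middle vertex group $\gp{a_{i-1},a_i,a_{i+1}}$. Its
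centralizer lies in that vertex group, whose image in $G_{n-1}$ has order
at most $p^2$. Hence non-trivial torsion elements of $G$ have centralizers
of order at most $p^2$.

The compatible sequences of generators form a generating set $\{a_y\}$ of
$G$, indexed by the Cantor set, and $a_y$ commutes with $a_{y'}$ when
$y,y'$ are the endpoints of a gap. Let $G$ act on a pro-$p$ tree with
trivial edge stabilizers. The unique vertex fixed by $a_y$ depends
continuously on $y$ and is the same at both endpoints of each gap.
Identifying these endpoints gives an interval, so this vertex is
independent of $y$ and is fixed by $G$. As $G$ is infinite and has torsion,
it is not a free product of finite and torsion free groups.
\end{example}

\begin{example}
\emph{An infinite second countable virtually free pro-$p$ group need not
split over a finite subgroup.} The construction is modelled on \cite{HZ10}.
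Let $E$ be the pro-$p$ HNN-extension of $\gp{a_0,a_1}\cong C_p\times C_p$
with $ta_0t^{-1}=a_1$. It maps onto $k[[\Z_p]]\rtimes\Z_p$ injectively on
the base group, so it is virtually free. Let $G$ be the subgroup generated
by the $a_i=t^ia_0t^{-i}$, $i\in\Z_p$. The same map shows that the $a_i$
are pairwise non-conjugate in $G$. In particular $G$ is infinite, and so it
satisfies condition (c) of Theorem \ref{ends}.

Suppose that $G$ splits over a finite subgroup $K$. For some $n$, no $a_i$
with $i\geq n$ an integer is conjugate into $K$. Each of these elements
fixes exactly one vertex of the standard tree, and it is the same vertex
for all of them because consecutive ones commute. The integers $i\geq n$
are dense in $\Z_p$, so $G$ fixes this vertex and the splitting is trivial.
\end{example}

\end{document}
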